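# Every proper subgroup of Sym(ω) may lie in a maximal subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Miller model, every proper subgroup of Sym(ω) is contained in a maximal subgroup. Together with a theorem of Baumgartner, Shelah and Thomas, this shows that the statement is independent of ZFC. We also prove independence of the corresponding statement for the transformation monoid $\omega^\omega$. For clones on ω, the statement is false in ZFC.

## 1. Introduction

Let $S=\mathrm{Sym}(\omega)$. Is every proper subgroup of $S$ contained in a maximal subgroup? The question goes back to the 1990 papers of Macpherson–Neumann [MN] and Macpherson–Praeger [MP].

The known positive results give sufficient conditions. For example, every subgroup that is not highly transitive lies in a maximal subgroup [MP]. Baumgartner, Shelah and Thomas [BST] proved that a counterexample consistently exists. As far as I know, it has remained open whether ZFC provides one. The containment question is still described as open in [Ca].

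The *relative rank* of a subgroup or subsemigroup is the least number of elements that must be added to generate the whole structure. An ideal on ω is *nontrivial* if it is proper, contains all finite sets, and contains an infinite set.

**Theorem A.** In the Miller model, every subgroup of $S$ preserves a nontrivial ideal or has finite relative rank. Consequently, every proper subgroup of $S$ lies in a maximal subgroup in that model. By [BST], the latter statement is independent of ZFC.

East, Mitchell and Péresse [EMP, §1] raise the same question for subsemigroups of the full transformation monoid. They prove sufficient conditions and expect a consistent counterexample. We prove both directions of independence.

**Theorem B.**

1. In the Miller model, every proper subsemigroup of $\omega^\omega$ lies in a maximal subsemigroup.
2. Under CH, some proper subsemigroup of $\omega^\omega$ lies in no maximal subsemigroup.

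Goldstern and Shelah constructed a proper clone contained in no maximal clone, on ω under CH [GS1] and on regular uncountable κ when $2^\kappa=\kappa^+$ [GS2]. As a complement to Theorems A and B, we remove the hypothesis for ω. This answers Gavrilov's question (see [GS2]) and a problem in [GP].

**Theorem C (ZFC).** Some proper clone on ω lies in no maximal clone.

We make no claims about uncountable base sets.

**Method.** The idea of [GS2] is to control generation by thinning and fusing infinitely branching trees until their nodes line up with closure points of a given function. There it produces a chain of proper clones. Our fusion argument resembles this, but serves to force generation. We thin and fuse Miller trees so that a new injection $g$ is revealed in blocks closed under a given permutation $p$. This makes $gpg^{-1}$ the restriction of an old permutation (Theorem 4).

The final reflection argument follows the pattern of [Mi] and [BS]. Theorem B(2) uses the rank scheme of [GS2, §1.1], and Theorem C uses the filter clones of [GS2, §1.2].

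## 2. Results used

Maps are composed from right to left, and "almost" means "with finitely many exceptions". A *moiety* is an infinite, coinfinite subset of ω. It is *full* for $H\le S$ if each of its permutations is induced by an element of $H$.

- **(F1)** A proper subgroup or subsemigroup of finite relative rank lies in a maximal one. This is Zorn's lemma.
- **(F2)** If $H\le S$ has a full moiety, then $S=\langle H,x\rangle$ for some $x$ ([MN, Lemma 2.4], [Be, Lemma 3]).
- **(F3)** $\omega^\omega=\pi S\iota$, where π is a surjection with all fibres infinite and ι is an injection onto a moiety. So $S$ has finite relative rank in $\omega^\omega$.

Miller forcing consists of the nonempty trees $T\subseteq\omega^{<\omega}$ in which every node has one or infinitely many immediate successors and extends to a node of the second kind. The Miller model $V_{\omega_2}$ is obtained from $V\models\mathrm{CH}$ by iterating this forcing $\omega_2$ times with countable support. Write $V_\alpha$ for the intermediate extensions. For the following standard facts see [BS], [Bl, §11.9] and [BJ, Chapter 7].

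- **(M1)** Cardinals are preserved. For $\alpha<\omega_2$, the model $V_\alpha$ satisfies CH, and $V_{\omega_2}$ is an extension of it by a countable support Miller iteration. For every function Φ from reals to reals in $V_{\omega_2}$, there is $\alpha<\omega_2$ with $\Phi{\restriction}V_\alpha\in V_\alpha$.
- **(M2)** The sets $S\cap V$ and $\omega^\omega\cap V$ are nonmeagre in $S$ and $\omega^\omega$, respectively.
- **(M3)** Every P-point of $V$ generates an ultrafilter in $V_{\omega_2}$.
- **(M4)** $\mathfrak g=\aleph_2$, so any $\aleph_1$ groupwise dense families have a common member.

A family of infinite sets is *groupwise dense* if it is closed under infinite almost-subsets and, for each partition of ω into finite intervals, contains a union of infinitely many of the intervals.

Brendle and Losada [BL] proved that $S$ is not the union of a chain of fewer than $\mathfrak g$ proper subgroups.

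We also use Shelah's first preservation theorem, in the form proved in [GK, §2]. Let $\sqsubseteq_j$ ($j\in\omega$) be increasing arithmetical relations on $\omega^\omega$ such that each set $\{f:f\sqsubseteq_j\eta\}$ is closed. Say that η *covers* $N$ if each $f\in N\cap\omega^\omega$ satisfies $f\sqsubseteq_j\eta$ for some $j$. Assume that every countable set is covered by some η.

A finite tuple $\bar f^*$ of reals *interprets* a tuple of names $\dot f_i$ under a condition $r$ if there are $r\ge r_0\ge r_1\ge\cdots$ with $r_t\Vdash\dot f_i{\restriction}t=f_i^*{\restriction}t$ for all $i,t$.

A forcing is *preserving* if the following holds. Suppose that η covers a countable $N\prec H(\chi)$ containing the forcing, a condition $r$, names $\dot f_i$, and an interpretation $\bar f^*$ of them under $r$. Then some $N$-generic $r'\le r$ forces that η covers $N[\Gamma]$, and that $f_i^*\sqsubseteq_j\eta$ implies $\dot f_i\sqsubseteq_j\eta$ for all $i,j$. Here Γ is the generic filter.

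**Preservation theorem [GK].** A countable support iteration of proper preserving forcings has a dense subforcing that is preserving.

## 3. A covering relation

Let $\mathbb I\subseteq 2^{\omega\times\omega}$ be the compact space of partial injections of ω. Write $x\equiv_t y$ if $x$ and $y$ agree on $t\times t$, and use the same notation coordinatewise for tuples. Put $x^{[n]}=x{\restriction}[n,\infty)$. For $g,h\in\mathbb I$,
$$h^{-1}g=\{(a,a'):g(a)=h(a')\}\in\mathbb I.$$

Inversion and $x\mapsto x^{[n]}$ are continuous, and so is $g\mapsto h^{-1}g$ for fixed $h$. Composition is not jointly continuous. However, the restrictions $g{\restriction}t$ and $h{\restriction}t$ determine $h^{-1}g$ on $t\times t$.

Let $A\subseteq\omega$ be infinite and $p\in\mathrm{Sym}(A)$. A *cut* of $p$ is a number $n$ with $p[A\cap n]=A\cap n$. Call $p$ *local* if it has infinitely many cuts.

A *frame* is a triple $\eta=(A,p,q)$ with $p\in\mathrm{Sym}(A)$ local and $q\in S$. It determines two closed subsets of $\mathbb I$:
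$$C=\{g:\ \forall a\in A\ \forall b\in\omega\ \ [(a,b)\in g\iff(p(a),q(b))\in g]\},$$
$$D=\{R:\ \forall a,b\in A\ \ [(a,b)\in R\iff(p(a),p(b))\in R]\}.$$
Both contain ∅ and are closed under $x\mapsto x^{[n]}$ for cuts $n$. The set $D$ is closed under inversion and does not depend on $q$. Moreover,
$$g,h\in C\ \Longrightarrow\ h^{-1}g\in D.\tag{1}$$

A *test* of size $m\ge1$ consists of elements $g^i_t,R^i_t,Q^{ik}$ of $\mathbb I$, for $i,k<m$ and $t\le\omega$, such that for all $t<\omega$,
$$g^i_t\equiv_t g^i_\omega,\qquad R^i_t\equiv_t R^i_\omega,\qquad (g^k_t)^{-1}g^i_t\equiv_t Q^{ik}.\tag{2}$$
The test is *relevant* if all $g^i_\omega$ lie in $C$ and all $R^i_\omega,Q^{ik}$ lie in $D$. It is *passed at* $t<\omega$ if all $g^i_t$ lie in $C$ and all $R^i_t$ lie in $D$.

For a countable $N\prec H(\chi)$, consider these requirements on η.

- **(C1)** For every $x\in\mathbb I\cap N$, we have $x^{[n]}\in C\cap D$ for some cut $n$, and hence for all larger cuts.
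- **(C2)** Every relevant test in $N$ is passed at some $t$.

By taking subsequences in $N$, (C2) also applies when the three kinds of sequences in (2) merely converge to the indicated limits. It then gives infinitely many $t$. By padding with ∅, the numbers of $g$'s and $R$'s may differ.

The order of quantifiers in the next lemma matters: $A$ is chosen before $p$.

**Lemma 1.** Let $N\prec H(\chi)$ be countable and $A_0\subseteq\omega$ infinite. There is an infinite $A\subseteq A_0$ such that, for every local $p\in\mathrm{Sym}(A)$, some frame $(A,p,q)$ satisfies (C1) and (C2).

*Proof.* **Choosing $A$.** Fix a nonprincipal ultrafilter $U\ni A_0$. For $R\in\mathbb I$, the graph joining $a$ to $R(a)\ne a$ has degree at most two, so it is 3-colourable. Hence there is $Z_R\in U$ such that $R\cap Z_R^2$ is empty or is the identity on $Z_R$.

List as $s_0,s_1,\dots$ all convergent sequences in finite powers of $\mathbb I$ that belong to $N$. We choose $a_0<a_1<\cdots$ and finite sets $\mathcal R_0\subseteq\mathcal R_1\subseteq\cdots\subseteq\mathbb I$.

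At step $l$, for each $j\le l$, take a term of $s_j$ that agrees with its limit on $\{a_0,\dots,a_{l-1}\}^2$. Put the entries of these terms into $\mathcal R_l$. Then choose
$$a_l\in A_0\cap\bigcap_{R\in\mathcal R_l}Z_R$$
above all defined values $a_i$, $R(a_i)$ and $R^{-1}(a_i)$ with $i<l$ and $R\in\mathcal R_l$.

Let $A=\{a_l:l\in\omega\}$. For $R\in\mathcal R_l$, the set $R\cap A^2$ is the union of $R\cap\{a_0,\dots,a_{l-1}\}^2$ with either ∅ or the identity on $\{a_i:i\ge l\}$.

Now let $p\in\mathrm{Sym}(A)$ be local. Taking $l$ large with $a_l$ a cut gives two facts.

- **(a)** For $R\in\mathbb I\cap N$, we have $R^{[n]}\in D$ for all large cuts $n$. (Use the constant sequence $R$.)
- **(b)** Every convergent sequence in $N$ with limit in $D^m$ has a term in $D^m$.

**Choosing $q$.** Call $\mathcal H\subseteq\mathbb I$ *coherent* if $h^{-1}g\in D$ for all $g,h\in\mathcal H$. We build an increasing sequence of finite coherent subsets of $N$, treating each $x\in\mathbb I\cap N$ and each test in $N$ once. Let $\mathcal H$ be the current set.

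To treat $x$, add $x^{[n]}$ for a large cut $n$. Coherence follows from (a), applied to $x^{-1}x$ and to the maps $h^{-1}x$ for $h\in\mathcal H$.

To treat a test, do nothing unless $\mathcal H\cup\{g^i_\omega:i<m\}$ is coherent and all $R^i_\omega,Q^{ik}$ lie in $D$. In that case the tuples
$$\big(R^i_t,\ (g^k_t)^{-1}g^i_t,\ h^{-1}g^i_t\big)_{i,k<m,\ h\in\mathcal H}$$
converge to a tuple of members of $D$. By (b), for some $t$ all entries lie in $D$. Add the maps $g^i_t$ to $\mathcal H$. This preserves coherence.

Let $\mathcal H_\infty$ be the union. Define
$$q(h(a))=h(p(a))\qquad(h\in\mathcal H_\infty,\ a\in A\cap\operatorname{dom}h).$$
Coherence says that $p$ permutes each set $A\cap\operatorname{dom}h$, and that $g(a)=h(a')$ if and only if $g(p(a))=h(p(a'))$. So $q$ is a well-defined permutation of $\bigcup_h h[A]$. Extend it by the identity. Then $\mathcal H_\infty\subseteq C$.

Together with (a), this gives (C1). If a test in $N$ is relevant, then by (1) we acted when treating it, so it is passed. ∎

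**Coding.** We now put (C1) and (C2) in the format of the preservation theorem. A real $e\in\omega^\omega$ codes the partial injection
$$\{(a,b):a\text{ is least with }e(a)=b+1\}.$$
Every partial injection has a code, and $e{\restriction}t$ determines its restriction to $t$.

Using a pairing function, regard $f\in\omega^\omega$ as a number $m=f(0)$ followed by countably many such codes. Call the coded maps the *components* of $f$. If $m=0$, let $x$ be the first component. If $m>0$, arrange the components in a fixed recursive way as a candidate for a test of size $m$.

Put $f\sqsubseteq_j\eta$ if η codes a frame and one of the following holds.

1. $m=0$, and $x^{[n]}\in C\cap D$ for some cut $n\le j$.
2. $m>0$, and (2) fails for some $t\le j$.
3. $m>0$, and one of the equivalences required for relevance fails at some $(a,b)\in j\times j$.
4. $m>0$, and the candidate is passed at some $t\le j$.

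These relations are increasing and arithmetical. For fixed $j$ and η, clauses 2 and 3 define clopen sets of $f$, and clauses 1 and 4 define closed sets. A frame covers a countable elementary submodel exactly when (C1) and (C2) hold. By Lemma 1, every countable set is covered.

## 4. The fusion argument

**Proposition 2.** Miller forcing is preserving for these relations.

Fix a countable $N\prec H(\chi)$ and a frame η covering it.

### Convergence and good pairs

The *stem* of a tree $T$ is its first splitting node. The *pieces* of $T$ are its subtrees through the immediate successors of the stem. They form an infinite maximal antichain below $T$. A *thinning* of $T$ is a stronger condition with the same stem.

Let $\dot z$ name a finite tuple from $\mathbb I$. Say that $T$ *converges on $\dot z$ to $z$* if, for each $w$, almost all pieces of $T$ force $\dot z\equiv_w z$. Convergence persists under thinning.

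Every $T$ has a thinning that converges on $\dot z$. Indeed, strengthen its $t$-th piece to decide $\dot z$ on $t\times t$, and use compactness to keep a convergent subsequence of pieces. If $T,\dot z\in N$, this can be done in $N$.

A *list* of shape $(m,m')$ is a tuple
$$L=(\dot g^0,\dots,\dot g^{m-1};\ \dot R^0,\dots,\dot R^{m'-1})$$
of names in $N$ for elements of $\mathbb I$. It records promises to put the names of its first part into $C$ and those of its second part into $D$. Let $\dot z_L$ consist of these names followed by names for all $(\dot g^k)^{-1}\dot g^i$. Put
$$K_L=C^m\times D^{m'+m^2}.$$
A pair $(T,L)\in N$ is *good* if $T$ converges on $\dot z_L$ to a point of $K_L$.

**Lemma 3.** Let $(T_t,L_t)_{t\in\omega}\in N$, where the lists have the same shape, and let $z\in K_{L_0}$. Suppose that, for each $w$, we have $T_t\Vdash\dot z_{L_t}\equiv_w z$ for almost all $t$. Then for infinitely many $t$ there is $T'_t\le T_t$ with $(T'_t,L_t)$ good.

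*Proof.* Working in $N$, strengthen $T_t$ to decide the restrictions to $t$ of all names in the first part of $L_t$. Then thin it to a tree $T'_t$ converging on $\dot z_{L_t}$, say to
$$z_t=(g^i_t,\ R^l_t,\ Q^{ik}_t)_{i,k,l}.$$
The hypothesis gives $z_t\to z$.

The restriction $g^i_t{\restriction}t$ equals the decided value. Therefore $(g^k_t)^{-1}g^i_t\equiv_t Q^{ik}_t$, and these composites converge to entries of $z$ that lie in $D$.

Apply (C2), using the $g^i_t$ as the $g$-sequences and both the $R^l_t$ and the $Q^{ik}_t$ as the $R$-sequences. We obtain $z_t\in K_{L_t}$ for infinitely many $t$. ∎

### Proof of Proposition 2

Suppose that a condition, finitely many names $\dot f_i$, and an interpretation $\bar f^*$ under that condition are given in $N$. We construct good pairs $(T_\sigma,L_\sigma)$ for $\sigma\in\omega^{<\omega}$. The trees $T_{\sigma^\frown n}$ will strengthen distinct pieces of $T_\sigma$, and each $L_{\sigma^\frown n}$ will extend $L_\sigma$. Each pair belongs to $N$, although the whole construction need not.

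**The root.** Take a witnessing sequence $(T_t)\in N$ for the interpretation. Let $j_i$ be least with $f_i^*\sqsubseteq_{j_i}\eta$. This relation is guaranteed by a finite initial segment of $f_i^*$, together with finitely many statements that a component of $f_i^*$, or a tail $x^{[n]}$ of one, lies in $C$ or $D$.

Let $L_\emptyset$ list names for the corresponding components and tails of the $\dot f_i$. Let $z$ be the value of $\dot z_{L_\emptyset}$ computed from $\bar f^*$. By (1), $z\in K_{L_\emptyset}$.

The conditions $T_t$ decide longer and longer restrictions of the listed maps in agreement with $\bar f^*$. So Lemma 3 applies. Choose a good pair $(T_\emptyset,L_\emptyset)$ with $T_\emptyset\le T_t$, where $t$ is large enough to force the required initial segments.

**Successors.** Enumerate in order type ω the following objects of $N$: the dense open sets, the names for elements of $\mathbb I$, and the names for tests of a specified size. At σ we treat object number $|\sigma|$. Write $(T,L)=(T_\sigma,L_\sigma)$, and let $\dot h$ range over the first part of $L$.

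In each case we find a sequence $(T_t,L_t)\in N$ satisfying the hypothesis of Lemma 3, with the $T_t$ below distinct pieces of $T$ and the $L_t$ extending $L$. The lemma then supplies the successors of σ.

*Case I: a dense open set.* Strengthen the $t$-th piece of $T$ to a member $T_t$ of the set. Put $L_t=L$.

*Case II: a name $\dot x$ for an element of $\mathbb I$.* Thin $T$ to $T'\in N$ converging on $\dot x$, on $\dot x^{-1}\dot x$, and on all $\dot h^{-1}\dot x$. By (C1), there is a cut $n$ such that the restrictions of all these limits to $[n,\infty)$ lie in $C\cap D$.

Add $\dot x^{[n]}$ to both parts of $L$, obtaining $L'$. The new composites are $(\dot x^{-1}\dot x)^{[n]}$, the maps $(\dot h^{-1}\dot x)^{[n]}$, and their inverses. Hence $(T',L')$ is good. Let the $T_t$ be the pieces of $T'$, and put $L_t=L'$.

*Case III: a name $(\dot g^i_s,\dot R^i_s,\dot Q^{ik})$ for a test.* Form $L'$ by adding the $\dot g^i_\omega$ to the first part of $L$, and the $\dot R^i_\omega,\dot Q^{ik}$ to the second. Thin $T$ to $T'\in N$ converging on $\dot z_{L'}$, say to $z'$.

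*Case IIIa: $z'\notin K_{L'}$.* As $K_{L'}$ is closed, there is $w$ such that no point of $K_{L'}$ is $\equiv_w z'$. Let the $T_t$ be the pieces of $T'$ that force $\dot z_{L'}\equiv_w z'$, and put $L_t=L$. Each $T_t$ forces $\dot z_{L'}\notin K_{L'}$.

*Case IIIb: $z'\in K_{L'}$.* For $s<\omega$, form $L^s$ by adding the $\dot g^i_s$ and $\dot R^i_s$ to the respective parts of $L$. It is forced that $\dot z_{L^s}$ converges as $s\to\infty$. Its limit $\dot y$ is obtained by replacing
$$\dot g^i_s,\quad \dot R^i_s,\quad (\dot g^k_s)^{-1}\dot g^i_s,\quad \dot h^{-1}\dot g^i_s,\quad (\dot g^i_s)^{-1}\dot h$$
with
$$\dot g^i_\omega,\quad \dot R^i_\omega,\quad \dot Q^{ik},\quad \dot h^{-1}\dot g^i_\omega,\quad (\dot g^i_\omega)^{-1}\dot h.$$
Every entry of $\dot y$ occurs in $\dot z_{L'}$, with the same target $C$ or $D$. So $T'$ converges on $\dot y$ to some $y\in K_{L^0}$.

In $N$, choose $T_t$ below the $t$-th piece of $T'$, and a number $s(t)$, such that $T_t\Vdash\dot z_{L^{s(t)}}\equiv_t\dot y$. Put $L_t=L^{s(t)}$. Lemma 3 applies with limit $y$.

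**The fused tree.** Let $T^*$ consist of all initial segments of the stems of the $T_\sigma$. It is a Miller tree, and its subtree through the stem of $T_\sigma$ is contained in $T_\sigma$. For each $n$, these subtrees with $|\sigma|=n$ form a maximal antichain below $T^*$.

Let $\Gamma\ni T^*$ be generic. Then there is $b\in\omega^\omega$ with $T_{b{\restriction}n}\in\Gamma$ for all $n$. By Case I, Γ is $N$-generic.

All promises along $b$ are kept. To see this, fix $L=L_{b{\restriction}n}$ and $w\in\omega$. For large $n'$, the tree $T_{b{\restriction}n'}$ decides $\dot z_L$ on $w\times w$, and it converges on $\dot z_L$ to a point of $K_L$. Thus $\dot z_L[\Gamma]$ agrees on $w\times w$ with a point of $K_L$. Since $K_L$ is closed, $\dot z_L[\Gamma]\in K_L$.

The promises at the root give $\dot f_i[\Gamma]\sqsubseteq_{j_i}\eta$. Case II gives (C1) for $N[\Gamma]$.

For (C2), take a test in $N[\Gamma]$ and the node of $b$ at which a name for it was treated. In Case IIIb the test is passed. In Case IIIa it is not relevant: relevance, the promises in $L$, and (1) would together give $\dot z_{L'}[\Gamma]\in K_{L'}$. So η covers $N[\Gamma]$. ∎

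### New injections conjugate old permutations to old permutations

**Theorem 4.** Let $W'$ be an extension of a model $W$ by a countable support iteration of Miller forcing. In $W$, let $A_0\subseteq\omega$ be infinite, and let Φ assign to each infinite $A\subseteq A_0$ a local permutation of $A$. For every injection $g:A_0\to\omega$ in $W'$, there are an infinite $A\subseteq A_0$ and a permutation $q$ of ω, both in $W$, such that
$$q(g(a))=g(\Phi(A)(a))\qquad\text{for all }a\in A.$$

*Proof.* Work in $W$. Miller forcing is proper, so by Proposition 2 and the preservation theorem the iteration has a dense preserving subforcing.

Given a condition in it and a name $\dot g$, take a countable $N\prec H(\chi)$ containing these data. Lemma 1 gives $A$. Put $p=\Phi(A)$, and take $q$ such that $(A,p,q)$ covers $N$. Some stronger condition forces that this frame covers $N[\Gamma]$. By (C1), it forces $q\dot g=\dot gp$ almost everywhere on $A$.

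By density, such $A$ and $q$ exist for the actual $g$. Two injections $A\to\omega$ that agree almost everywhere differ by left multiplication by a finitary permutation. Correct $q$ by that permutation, which belongs to $W$. ∎

## 5. Maximal subgroups

In this section we work in the Miller model.

**Lemma 5.** A subgroup of $S$, or a subsemigroup of $\omega^\omega$, of relative rank at most $\aleph_1$ has finite relative rank.

*Proof.* Otherwise, enumerate a relative generating set of least size κ, where $\aleph_0\le\kappa\le\aleph_1$. Adding its proper initial segments expresses the whole structure as the union of a chain $(M_\xi)_{\xi<\kappa}$. By minimality of κ, every $M_\xi$ has infinite relative rank.

For groups this contradicts (M4) and [BL]. For semigroups, the nonempty sets $\{s\in S:s,s^{-1}\in M_\xi\}$ form a chain of groups with union $S$. So some $M_\xi$ contains $S$, contradicting (F3). ∎

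The next use of groupwise density is in the spirit of [BL].

**Lemma 6.** For each $\alpha<\omega_2$ there is an infinite $B\subseteq\omega$ such that:

- every $q\in S\cap V_\alpha$ agrees on $B$ with a member of $S\cap V$;
- every $f\in\omega^\omega\cap V_\alpha$ agrees on $B$ with a member of $\omega^\omega\cap V$.

*Proof.* For $q\in S$, consider the infinite sets on which $q$ almost agrees with some member of $S\cap V$. Given an interval partition, the permutations agreeing with $q$ on infinitely many of its intervals form a dense $G_\delta$ subset of $S$. By (M2), one of them lies in $V$. So the family is groupwise dense. The same argument works in $\omega^\omega$.

There are $\aleph_1$ such families for maps in $V_\alpha$. By (M4), they have a common member $B$. Finite corrections, which stay in $V$, make the agreement exact. ∎

We also need the standard fact that local permutations generate $\mathrm{Sym}(A)$. It suffices to check this for $A=\omega$. Given $f\in S$, choose $0=n_0<n_1<\cdots$ with $f[n_k]\cup f^{-1}[n_k]\subseteq n_{k+1}$. Then $n_{2k}\subseteq f[n_{2k+1}]\subseteq n_{2k+2}$. So some permutation $u$ preserving each interval $[n_{2k},n_{2k+2})$ maps each $f[n_{2k+1}]$ onto $n_{2k+1}$. Both $u$ and $uf$ are local.

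**Proof of Theorem A.** Suppose that $G\le S$ preserves no nontrivial ideal. Put $H=\langle G,S\cap V\rangle$. We claim that $H$ has a full moiety.

If not, choose for each moiety $A$ a local permutation $\Phi(A)$ of $A$ that no element of $H$ induces. By (M1), fix $\alpha<\omega_2$ with $\Phi{\restriction}V_\alpha\in V_\alpha$. Take $B$ from Lemma 6.

The finite sets and the $G$-translates of $B$ generate a $G$-invariant ideal. By assumption it is improper, so finitely many translates of $B$ almost cover ω. One of them belongs to the ultrafilter generated by a P-point of $V$, by (M3). Hence there are $g\in G$ and a moiety $A_0\in V$ with $g[A_0]\subseteq B$.

Apply Theorem 4 over $V_\alpha$. We obtain an infinite $A\subseteq A_0$ and $q\in S\cap V_\alpha$ with $qg=g\Phi(A)$ on $A$. Choose $h\in S\cap V$ agreeing with $q$ on $B$. Then $g^{-1}hg\in H$ induces $\Phi(A)$ on $A$. This contradiction proves the claim.

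By (F2), $G$ has relative rank at most $\aleph_1$. By Lemma 5, its relative rank is finite. This proves the dichotomy.

Finally, let $G$ be proper. If it has finite relative rank, apply (F1). Otherwise it preserves a nontrivial ideal $I$. An infinite member $A$ of $I$ is a moiety and is full for the stabiliser of $I$. This stabiliser is proper, since it contains no permutation exchanging $A$ with its complement. By (F2) and (F1), it lies in a maximal subgroup, which then contains $G$. ∎

## 6. Maximal subsemigroups

### Proof of Theorem B(1)

Work in the Miller model, and suppose that a proper subsemigroup $M$ lies in no maximal one. By (F1), every proper subsemigroup containing $M$ has infinite relative rank. By Lemma 5,
$$H=\langle M,\omega^\omega\cap V\rangle$$
is proper. By (F3), it does not contain $S$.

Let
$$J=\{f\in\omega^\omega: fh\text{ is noninjective for every }h\in H\}.$$
Then $\omega^\omega J\subseteq J$ and $JH\subseteq J$, so $H\cup J$ is a subsemigroup. It is proper because $J$ contains no permutation.

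No $f\in J$ has infinite range. Otherwise, choose $e$ with $fe$ injective. Then $\omega^\omega=\omega^\omega fe\subseteq Je$, so $H\cup J$ would have finite relative rank.

For each $e\in\omega^\omega$ choose $\Psi(e)\notin\langle H,e\rangle$. Fix $\alpha<\omega_2$ with $\Psi{\restriction}V_\alpha\in V_\alpha$, and take $B$ from Lemma 6. A map that is the identity on $B$ and constant off $B$ does not belong to $J$. Hence some injection $g\in H$ maps a cofinite set $A_0$ into $B$.

For infinite $A\subseteq A_0$, let $\Phi(A)$ have cycles of lengths $1,2,3,\dots$ on consecutive elements of $A$. Obtain $A,q\in V_\alpha$ from Theorem 4. Define two maps in $V_\alpha$:

- $e(n)$ is the least element of the cycle of $\Phi(A)$ of length $n+1$;
- $\ell(b)=n$ if $b$ lies on a $q$-cycle of length $n+1$, and $\ell(b)=0$ if its cycle is infinite.

Then $\ell ge$ is the identity. Choose $h\in\omega^\omega\cap V$ agreeing with $\Psi(e)\ell$ on $B$. Now $\Psi(e)=hge\in\langle H,e\rangle$, a contradiction. ∎

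### Proof of Theorem B(2)

Assume CH. We construct an unbounded function $\rho:\omega^\omega\to\omega_1$ such that:

- **(R1)** $\rho(fg)\le\max(\rho(f),\rho(g))$;
- **(R2)** if $\rho(h)<\rho(f)$, then $h=vfu$ for some $u,v$ of rank 0.

This suffices. Suppose that a subsemigroup contains $M=\rho^{-1}(0)$ and omits some $h$. By (R2), its ranks are bounded by $\rho(h)$. So it is properly contained in one of the proper subsemigroups $\{f:\rho(f)\le\gamma\}$.

**Stages.** Say that a family *captures* $f$ if finitely many graphs of its members cover the graph of $f$.

A *stage* is a countable monoid $E\subseteq\omega^\omega$ containing the constants, with a function $\rho:E\to\omega_1$ satisfying (R1). We require that the identity and the constants have rank 0. We also require that $E_\beta=\{d\in E:\rho(d)\le\beta\}$ captures no element of $E$ of rank greater than β. Start with the identity and the constants.

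Suppose that we adjoin finitely many generators, each labelled by a countable ordinal. Let $F_\beta$ be generated by $E_\beta$ and the new generators with labels at most β. Give each element of the enlarged monoid the least rank β such that $F_\beta$ captures it. This defines a stage. It extends the old one provided that
$$F_\beta\text{ does not capture }k\qquad\text{whenever }k\in E\text{ and }\beta<\rho(k).\tag{3}$$

Any function can be adjoined with a label γ above all existing ranks, since then $F_\beta=E_\beta$ for $\beta<\gamma$. If the function eventually dominates every member of $E$, it receives rank γ.

It remains to show that, given $f,h\in E$ with $\rho(h)<\rho(f)$, we can adjoin $u,v$ with label 0 so that $vfu=h$. A bookkeeping recursion of length $\omega_1$, taking unions at limits, then completes the construction.

**Choosing $u$ and $v$.** Fix $k\in E$ and $\beta<\rho(k)$. The sets $\{x:d(x)\ne k(x)\}$, for $d\in E_\beta$, have infinite finite intersections, because $E_\beta$ contains the constants and does not capture $k$. By diagonalisation, choose an infinite $Z_{k,\beta}$ on which:

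- each $d\in E_\beta$ differs from $k$ almost everywhere;
- each $d\in E$ is almost constant or almost injective;
- each $d\in E$ almost equals $k$ or differs from it almost everywhere.

Fix nonprincipal ultrafilters $U_{k,\beta}\ni Z_{k,\beta}$.

Put $Z=Z_{f,\rho(h)}$. The map $f$ is almost injective on $Z$. Choose an infinite $Z'\subseteq Z$ on which it is injective, such that $f[Z']$ belongs to none of the countably many nonprincipal ultrafilters of the form $d(U_{k,\beta})$ with $d\in E$. This is possible because a nonprincipal ultrafilter contains at most one member of an almost disjoint family.

Choose an increasing $u:\omega\to Z'$ so fast that, for each $d\in E$ almost injective on $Z$:

- **(i)** for almost all $n$, we have $du(n)\ne fu(n')$ for every $n'\ne n$;
- **(ii)** $du$ eventually exceeds the identity and each function
$$y\mapsto\max\{k(x):x\in Z_{k,\beta},\ d_0(x)\le y\},$$
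where $d_0\in E$ is almost injective on $Z_{k,\beta}$, and $\max\emptyset=0$.

There are countably many requirements. At step $n$, any sufficiently large value in $Z'$ meets the first $n$ of them with respect to the earlier values.

Put $v(fu(n))=h(n)$, and let $v$ be 0 elsewhere. Then $vfu=h$.

**Checking (3).** For $d\in E_\beta$, the map $vdu$ almost equals a member of $E_\beta$. Indeed, if $d$ almost equals $f$ on $Z$, then $\beta>\rho(h)$ and $vdu$ almost equals $h$. Otherwise $vdu$ is almost constant, either because $d$ is almost constant on $Z$ or by (i).

Fix $k,\beta$ and work modulo $U=U_{k,\beta}$. By the choice of $Z'$, each $vd$ with $d\in E$ is constant modulo $U$. A function that is not constant modulo $U$ avoids any given finite set on a member of $U$. So induction on word length, using the previous paragraph, shows that each $w\in F_\beta$ agrees modulo $U$ with a word
$$d_mu\,d_{m-1}u\cdots d_1u\,d_0\qquad(m\ge0,\ d_i\in E_\beta).$$

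If $m=0$, or the word is constant modulo $U$, it differs from $k$ modulo $U$. Otherwise $d_0$ is almost injective on $Z_{k,\beta}$, and $d_1,\dots,d_m$ are almost injective on $Z$. By (ii), the word then exceeds $k$ almost everywhere on $Z_{k,\beta}$.

Thus every member of $F_\beta$ differs from $k$ on a member of $U$. This proves (3). ∎

## 7. Clones

A *Q-point* is a nonprincipal ultrafilter which, for every partition of ω into finite sets, has a member meeting each part at most once. Laflamme and Zhu [LZ] proved in ZFC that there is a nonprincipal ultrafilter $U$ on ω none of whose finite-to-one images is a Q-point. Fix such a $U$.

Following [GS2, §1.2], put $h_A(x)=\min\{a\in A:a>x\}$. For a nonprincipal ultrafilter $F$, let $\mathscr C_F$ consist of the finitary operations $f$ for which there are $A\in F$ and $k\in\omega$ with
$$f(\vec x)\le h_A^k(\max\vec x)\qquad\text{for all }\vec x.$$
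This is a clone, since $h_{A\cap A'}\ge h_A,h_{A'}$.

If $F$ is not a Q-point, then $\mathscr C_F$ is proper. To see this, take a partition witnessing the failure, and let $f(x)$ be the maximum of the part containing $x$. If $f\le h_A^k$ with $A\in F$, then $A$ meets each part at most $k+1$ times. So some subset of $A$ in $F$ meets each part at most once, a contradiction.

**Proof of Theorem C.** The clone $\mathscr C_U$ is proper. Let $\mathscr E\supseteq\mathscr C_U$ be any proper clone. We show that it is not maximal.

The clone $\mathscr E$ contains all operations bounded by the maximum of their arguments. Hence it is closed downwards: if $f\le g\in\mathscr E$, substitute $g(\vec x)$ for $y$ in $\min(f(\vec x),y)$.

For $f\in\mathscr E$, it also contains the nondecreasing function
$$\bar f(x)=\max\{f(\vec y):\max\vec y\le x\},$$
because $\bar f(x)=f(r_1(x),\dots,r_m(x))$ for suitable maps with $r_i(x)\le x$.

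Since $\mathscr E$ is proper and closed downwards, it omits an increasing unary function $t$ with $t(x)>x$. Put $a_0=0$ and $a_{n+1}=t(a_n)$. Let π map $[a_n,a_{n+1})$ to $a_n$, and put $F=\pi(U)$. Then $\mathscr C_F$ is proper. It contains $t$, since $t\le h_{\operatorname{ran}\pi}^2$.

Given $f\in\mathscr E$, let $X=\{a_n:\bar f(a_n)<a_{n+2}\}$. We claim that $X\in F$. Otherwise $A=\omega\setminus\pi^{-1}[X]\in U$. For any $x$, if $h_A(x)\in[a_n,a_{n+1})$, then
$$\bar f(h_A(x))\ge\bar f(a_n)\ge a_{n+2}=t(a_{n+1})\ge t(x).$$
This would put $t$ in $\mathscr E$, so the claim holds.

Now $\bar f(x)\le\bar f(h_X(x))\le h_X^3(x)$ for all $x$. Hence $f\in\mathscr C_F$. So $\mathscr E$ is properly contained in the proper clone $\mathscr C_F$. ∎
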